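\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsthm,amsmath,amscd,framed}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{frontmatter}

\title{Uniqueness for the Korteweg--de Vries equation\\ without conditions at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real solution of the Korteweg--de Vries equation on a strip $\R\times[0,T]$, subject to no condition at infinity, is determined by its initial value whenever the initial Schr\"odinger operator is limit point at $+\infty$. This covers all initial values bounded below by $-Cx^2$ for large $x$, and smooth counterexamples show that the exponent 2 is optimal. In general the missing datum is a canonical system, namely the limit of the Schr\"odinger canonical systems of the solution as $t\downarrow0$.
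\end{abstract}

\end{frontmatter}

\section{Introduction}\label{secintro}

We consider the question of whether a real solution of the Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
q_t+q_{xxx}=6qq_x,\qquad (x,t)\in\R\times[0,T],
\end{equation}
is determined by its initial value when nothing is assumed about the solution as $|x|\to\infty$. For the linear equation $q_t+q_{xxx}=0$ the answer is negative, as it is for the heat equation \cite{Tyc}. Cohen and Kappeler \cite{CK} carried part of this phenomenon over to KdV. They found a nonzero smooth solution with zero initial value on a region $0<t<h(x)$, and another example of nonuniqueness on a quadrant. These examples leave the case of a whole strip open, and we know of no later work that decides it.

The uniqueness theorems known to us all restrict the solution at infinity. Zhou \cite{Zhou} treated solutions bounded in $L^2(\R)$, and Babin, Ilyin and Titi \cite{BIT} treated periodic $L^2$ solutions. Smooth solutions of limited growth were studied in \cite{BS,KPV,Men}. The closest result is that of Chapouto, Killip and Vi\c{s}an \cite{CKV}, who proved uniqueness among bounded solutions. Some restriction looks unavoidable, since signals travel arbitrarily fast and the linear equation does need one. An argument without restrictions must therefore draw on the nonlinearity.

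Our aim is to give such an argument. We state its outcome in the framework of Hur \cite{Hur}, who placed Schr\"odinger operators inside the compact space of trace-normed canonical systems and took limits there, using de Branges theory \cite{deB,Win} to pass between coefficients and $m$ functions. In this way Hur showed that every canonical system is a limit of Schr\"odinger ones. We apply this point of view to the operators $-d^2/dx^2+q(x,t)$ on $(0,\infty)$ as $t\downarrow0$. Their canonical systems turn out to have a limit $H^*$. This limit begins with the canonical system of $q(0)$, but it can continue past the point corresponding to $x=+\infty$. The extra piece records everything that enters the solution from infinity. In the limit point case there is no room for it, and the solution is unique. The box summarizes the construction.

\begin{framed}
\begin{center}
\small
$\begin{CD}
\textbf{Solution $q(t)$, $t>0$} @>{t\downarrow0}>> \textbf{Initial value $q(0)$}\\
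@VVV @AA{\text{initial segment}}A\\
\textbf{Canonical systems $H_{q(t)}$} @>{\text{weak-}*}>> \textbf{Initial canonical system $H^*$}
\end{CD}$
\end{center}
\end{framed}

The argument rests on two ingredients. The first is a monotonicity formula for solutions of the Lax pair \cite{Lax}. It has a compactly supported weight and does not contain $q$, so it holds however wild $q$ is far away. It shows that the time equation of the Lax pair transports Weyl solutions, a fact known under boundedness assumptions \cite{LY,Ryb}. The second is a Phragm\'en--Lindel\"of argument which converts this transport into uniqueness. Weyl functions have also been used to construct solutions of KdV with nondecaying data; see \cite{GRR,Kot}.

We add two comments. The proof works for solutions which are only locally square integrable in $x$, uniformly in $t$, so it also recovers uniqueness in the classes of \cite{BIT,CKV,Zhou}. The result can be viewed as a dispersive counterpart of Widder's theorem on positive temperatures \cite{Wid}, which gives uniqueness without growth conditions for the viscous Burgers equation.\\

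Section \ref{secpre} collects the background, and Section \ref{secmain} states the results. The monotonicity formula is derived in Section \ref{secwave}; the justification of the Lax pair for rough solutions is deferred to Appendix A. We construct $H^*$ in Section \ref{secinit}, prove uniqueness in Section \ref{secpf}, and give the counterexamples in Section \ref{secex}.

\section{Preliminaries}\label{secpre}

\subsection{Solutions of the KdV equation}
A \textit{solution on $[0,T]$} is a family of real functions $q(t)=q(\cdot,t)\in L^2_{loc}(\R)$ such that $t\mapsto q(t)$ is weakly continuous, hence bounded, in $L^2(-R,R)$ for every $R$, and
\[
q_t+q_{xxx}=3(q^2)_x
\]
holds in the sense of distributions on $\R\times(0,T)$. The bounds may depend on $R$ in any way. Classical solutions are included, and so is every distributional solution in $L^\infty(0,T;L^2_{loc})$ after a change on a null set of times. A solution on an open time interval means a solution on each compact subinterval. If $q$ is a solution on $[0,T]$, so is
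\begin{equation}\label{reflect}
q(-x,T-t).
\end{equation}

\subsection{Schr\"odinger equations and admissible solutions}
For real $V\in L^2_{loc}(\R)$ consider
\begin{equation}\label{Se}
-\psi''+V\psi=z\psi .
\end{equation}
When $V=q(t)$, the solution with given Cauchy data at $0$ is continuous in $t$ with values in $C^1[-R,R]$. Indeed, it is bounded in $H^2(-R,R)$ by Gronwall's inequality, and weak continuity of $q$ identifies every subsequential limit.

Let $z$ lie in the upper half plane $\C^+$ and let $\psi\not\equiv0$ solve (\ref{Se}). Put
\begin{equation}\label{defM}
M=\frac{\im(\overline\psi\psi')}{\im z},\qquad\text{so that}\qquad M'=-|\psi|^2 .
\end{equation}
Thus $M$ is strictly decreasing. We call $\psi$ \textit{right admissible} if $M(+\infty)\ge0$, and \textit{left admissible} if $M(-\infty)\le0$. A right admissible solution has no zeros and satisfies
\begin{equation}\label{adm}
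\im\frac{\psi'}{\psi}>0\ \text{ on }\R,\qquad \int_0^\infty|\psi|^2\le M(0).
\end{equation}
The reflection $x\mapsto-x$ exchanges the two notions.

The values $\psi'(0)/\psi(0)$ of the right admissible solutions form Weyl's limit point or limit disc \cite{CL,Weid}. If $V$ is limit point at $+\infty$, there is exactly one value, the Weyl--Titchmarsh function $m_V(z)$. It is a Herglotz function, that is, a holomorphic map of $\C^+$ to itself. If $V$ is limit circle at $+\infty$, there are two linearly independent right admissible solutions for each $z\in\C^+$.

Each of the following classical conditions implies the limit point case at $+\infty$: $V(x)\ge-Cx^2$ for large $x$ \cite{CL,Weid}; or (\ref{Se}) has an eventually positive solution for some real $z$ \cite{Har}. The second holds if $\sup_{x>0}\int_x^{x+1}|V|<\infty$.

We need a version of Atkinson's estimate \cite{Atk} that is uniform over the Weyl disc.

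\begin{Lemma}\label{asym}
Let $z=k^2$ with $\arg k\in\{\pi/8,3\pi/8\}$, and let $\|V\|_{L^2(x-1,x+1)}\le B$. There is $C$, depending only on $B$, such that for $|k|\ge C$
\[
\Big|\frac{\psi'(x)}{\psi(x)}\mp ik\Big|\le C|k|^{-1/2}
\]
for every right admissible (upper sign) or left admissible (lower sign) solution $\psi$.
\end{Lemma}

\begin{proof}
By symmetry, take $x=0$ and $\psi$ right admissible. On $[0,1]$ the Volterra equations
\begin{align*}
g_+(y)&=1+\int_y^1\frac{e^{2ik(s-y)}-1}{2ik}V(s)g_+(s)\,ds,\\
g_-(y)&=1+\int_0^y\frac{e^{2ik(y-s)}-1}{2ik}V(s)g_-(s)\,ds
\end{align*}
produce solutions $f_\pm=e^{\pm iky}g_\pm$ of (\ref{Se}). We have $g_\pm=1+O(|k|^{-1})$ and, by the Cauchy--Schwarz inequality, $g_\pm'=O(|k|^{-1/2})$. Hence $\mu_\pm:=f_\pm'/f_\pm=\pm ik+O(|k|^{-1/2})$.

Write $\psi=\alpha f_++\beta f_-$ and $m=\psi'/\psi$. Then
\[
\beta f_-\,(m-\mu_-)=\alpha f_+\,(\mu_+-m).
\]
By (\ref{adm}), $\im(m-\mu_-)\ge\frac12\re k$ for large $|k|$, so $(\mu_+-m)/(m-\mu_-)$ is bounded. Evaluating at $y=1$ gives $|\beta|\le C|\alpha|e^{-2\im k}$. Therefore $m(0)=\mu_+(0)+O(|k|e^{-2\im k})$.
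\end{proof}

\subsection{Canonical systems and their topology}
Let $\V_+$ be the set of measurable functions $H$ on $(0,\infty)$ whose values are real positive semidefinite $2\times2$ matrices of trace one. We give it the weak-$*$ topology of $L^\infty$. For $H\in\V_+$ and $z\in\C^+$ the canonical system
\[
Jy'=zHy,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
has, up to a factor, one nontrivial solution with $\int_0^\infty y^*Hy<\infty$, and one sets $m_H(z)=y_2(0)/y_1(0)$.

For a potential $V$, let $u_0,v_0$ solve (\ref{Se}) with $z=0$ and Cauchy data $(1,0)$, $(0,1)$ at $0$. Define
\begin{equation}\label{HV}
s(x)=\int_0^x(u_0^2+v_0^2),\qquad
H_V(s(x))=\frac1{u_0^2+v_0^2}\begin{pmatrix}u_0^2&u_0v_0\\u_0v_0&v_0^2\end{pmatrix}(x).
\end{equation}
This \textit{Schr\"odinger canonical system} lives on $(0,s_V)$, where $s_V=s(+\infty)$. We use two facts from \cite[Propositions 4.1 and 5.1]{Hur}; the second goes back to de Branges and Winkler \cite{deB,Win}.

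\begin{enumerate}
\item[(H1)] $s_V=\infty$ if and only if $V$ is limit point at $+\infty$. In that case $H_V\in\V_+$ and $m_{H_V}=m_V$.
\item[(H2)] The map $H\mapsto m_H$ is a homeomorphism from $\V_+$ onto the set consisting of the Herglotz functions and the constants in $\R\cup\{\infty\}$, with locally uniform convergence on $\C^+$.
\end{enumerate}

\section{Main results}\label{secmain}

Our answer to the question of the introduction is the following.

\begin{Theorem}\label{Unique}
Let $q_0\in L^2_{loc}(\R)$ be real and limit point at $+\infty$. Then (\ref{kdv}) has at most one solution on $[0,T]$ with $q(0)=q_0$.
\end{Theorem}

The hypothesis concerns only the initial value, and only its right end. It holds if $q_0$ is bounded, square integrable or periodic, and it holds if $q_0(x)\ge-Cx^2$ for large $x$. In particular, a real classical solution on a strip which vanishes at $t=0$ vanishes identically.

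Theorem \ref{Unique} is a special case of a statement with no hypothesis on $q_0$.

\begin{Theorem}\label{Initial}
Let $q$ be a solution on $[0,T]$ with $q(0)=q_0$. Then $q(t)$ is limit point at $+\infty$ for $t>0$ and at $-\infty$ for $t<T$. The limit
\[
H^*=\lim_{t\downarrow0}H_{q(t)}
\]
exists in $\V_+$ and agrees with $H_{q_0}$ almost everywhere on $(0,s_{q_0})$. Two solutions on $[0,T]$ with the same initial value are equal if and only if they have the same $H^*$.
\end{Theorem}

We call $H^*$ the \textit{initial canonical system} of $q$. Its part on $(s_{q_0},\infty)$ is not redundant.

\begin{Theorem}\label{Example}
For every $\eps>0$ there is $q_0\in C^\infty(\R)$, rapidly decreasing at $-\infty$ and satisfying
\[
-C\big(1+\max(x,0)\big)^{2+\eps}\le q_0(x)\le0,
\]
which is the initial value of a family $q^\vartheta\in C^\infty(\R\times[0,\infty))$, $|\vartheta|\le1/4$, of real solutions of KdV. Distinct members of the family differ at every time $t>0$.
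\end{Theorem}

In some situations the limit point hypothesis is automatic.

\begin{Corollary}\label{Cor}
\begin{enumerate}
\item[(a)] Two solutions of KdV on an open time interval which agree at one time agree at all times.
\item[(b)] For any solution on an open time interval, the operators $-d^2/dx^2+q(t)$ in $L^2(\R)$ are self-adjoint on their maximal domains and are unitarily equivalent to each other.
\item[(c)] Two smooth real solutions of the defocusing modified KdV equation $p_t+p_{xxx}=6p^2p_x$ on $\R\times[0,T]$ with the same initial value are equal.
\end{enumerate}
\end{Corollary}

Remark. Theorem \ref{Initial} also shows that an initial value which is limit circle at $-\infty$, such as $-x^4$, has no solution on any strip $\R\times[0,T]$. We do not determine which pairs $(q_0,H^*)$ come from solutions. Nor do we treat solutions rougher than $L^2_{loc}$, such as those of \cite{KV}.

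\section{Wave functions}\label{secwave}

Fix a solution $q$ on $[0,T]$. A \textit{wave function} with parameter $z\in\C$ is a function $\psi$ on $\R\times[0,T]$, continuous together with $\psi_x$, such that $\psi(\cdot,t)$ solves (\ref{Se}) with $V=q(t)$ for each $t$, and
\begin{equation}\label{time}
\psi_t+\psi_{xxx}=3(q+z)\psi_x
\end{equation}
in the sense of distributions. For smooth $q$, (\ref{time}) is the familiar equation $\psi_t=(2q+4z)\psi_x-q_x\psi$ of the Lax pair.

\begin{Proposition}\label{Lax}
Every solution of (\ref{Se}) with $V=q(0)$ is the initial value of exactly one wave function. Let $u,v$ be the wave functions with Cauchy data $(1,0)$, $(0,1)$ at $(x,t)=(0,0)$. For fixed $(x,t)$, the functions $u,u_x,v,v_x$ are entire in $z$, real for real $z$, and bounded by $C\exp(C|z|^{3/2})$.

If $\phi,\psi$ are wave functions with parameters $\zeta,z$, then $W=\phi\psi_x-\phi_x\psi$ satisfies, in the sense of distributions,
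\begin{equation}\label{Wt}
W_t=(\zeta-z)\big[6\phi_x\psi_x-(\phi\psi)_{xx}+3(\zeta+z)\phi\psi\big].
\end{equation}
\end{Proposition}

These assertions are local in $x$ and are classical for smooth $q$. The proof for our class of solutions is in Appendix A.

Taking $\zeta=z$ shows that Wronskians do not depend on $t$. Hence a wave function may be prescribed at any one time. Taking $z\in\C^+$ and $\phi=\overline\psi$ gives, for the function $M(x,t)$ of (\ref{defM}),
\begin{equation}\label{Mt}
M_t=(|\psi|^2)_{xx}-6|\psi_x|^2-6(\re z)|\psi|^2 .
\end{equation}
The potential has disappeared. The term $-6|\psi_x|^2$ has a sign, as in Kato's smoothing identity \cite{Kato}, and for a suitable weight it absorbs the first term completely.

\begin{Proposition}\label{Mono}
Let $\psi\not\equiv0$ be a wave function with $z\in\C^+$, and put $c=3-6\re z$. For every $\xi\in\R$ the function
\[
\mathcal M(\xi,t)=\int_{-\pi/2}^{\pi/2}M(\xi+ct+y,t)\cos^3y\,dy
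\]
is nonincreasing in $t$. Consequently, if $\psi$ is right admissible at some time, it is so at all earlier times. If it is left admissible at some time, it is so at all later times.
\end{Proposition}

\begin{proof}
Let $h=\cos(x-\xi-ct)$ for $|x-\xi-ct|<\pi/2$, and $h=0$ elsewhere. The weight $h^3$ is of class $C^2$, so it can be used to test (\ref{Mt}). Since $(h^3)_t=-c(h^3)_x$ and $M_x=-|\psi|^2$, we obtain
\[
\partial_t\mathcal M=\int\Big[(h^3)_{xx}|\psi|^2-6h^3|\psi_x|^2-3h^3|\psi|^2\Big]dx .
\]
Where $h>0$, expanding the derivatives gives
\[
(h^3)_{xx}|\psi|^2-6h^3|\psi_x|^2
=-6h|(h\psi)_x|^2-3h^2h_{xx}|\psi|^2+6\big(h^2h_x|\psi|^2\big)_x ,
\]
and there $h_{xx}=-h$. The last term integrates to zero. Thus
\begin{equation}\label{monotone}
\partial_t\mathcal M=-6\int h\,|(h\psi)_x|^2\,dx\le0 .
\end{equation}
Letting $\xi\to\pm\infty$, we see that the extended real numbers $M(\pm\infty,t)$ are nonincreasing in $t$. The last two assertions follow.
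\end{proof}

\section{Initial canonical systems}\label{secinit}

We can now construct $H^*$ and identify its $m$ function.

\begin{Proposition}\label{Hstar}
Let $q$ be a solution on $[0,T]$ with $q(0)=q_0$.
\begin{enumerate}
\item[(a)] $q(t)$ is limit point at $+\infty$ for $t>0$ and at $-\infty$ for $t<T$.
\item[(b)] As $t\downarrow0$, $H_{q(t)}$ converges to some $H^*\in\V_+$. The function $m^*=m_{H^*}$ is Herglotz, and for $z\in\C^+$ the wave function $u+m^*(z)v$ is right admissible at every $t\in[0,T]$.
\item[(c)] $H^*=H_{q_0}$ almost everywhere on $(0,s_{q_0})$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Suppose that $q(t_1)$ is limit circle at $+\infty$ for some $t_1>0$. Take $z=i$ and two wave functions $\psi_1,\psi_2$, with Wronskian $W\ne0$, which are right admissible at $t_1$. By Proposition \ref{Mono} they are right admissible on $[0,t_1]$. Their functions $M_j$ are continuous, so (\ref{adm}) gives
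\begin{equation}\label{bounds}
0<M_j(x,t)\le C,\qquad \int_0^\infty|\psi_j(y,t)|^2dy\le C
\qquad(x\ge0,\ 0\le t\le t_1).
\end{equation}
Choose $0\le\chi\in C_c^\infty(0,1)$ with integral one, and put $\chi_R=\chi(\cdot-R)$ for $R>0$. Testing (\ref{Mt}) with $\chi_R$ and using (\ref{bounds}) shows that
\[
\sup_{R>0}\int_0^{t_1}\!\!\int\chi_R|\partial_x\psi_j|^2\,dx\,dt<\infty .
\]
On the other hand, $\int_0^{t_1}\!\int\chi_R|\psi_j|^2\to0$ as $R\to\infty$, by (\ref{bounds}) and dominated convergence. The Cauchy--Schwarz inequality yields
\[
t_1W=\int_0^{t_1}\!\!\int\chi_R\big(\psi_1\partial_x\psi_2-\psi_2\partial_x\psi_1\big)\,dx\,dt\longrightarrow0,
\]
a contradiction. The statement at $-\infty$ follows from the symmetry (\ref{reflect}).

(b) For $z\in\C^+$ let $\psi$ be a wave function which is right admissible at time $T$, hence at all times. After normalization, $\psi=u+m^*(z)v$ with $m^*(z)\in\C^+$. By (a) and continuity,
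\[
m_{q(t)}(z)=\frac{\psi_x(0,t)}{\psi(0,t)}\longrightarrow m^*(z)\qquad(t\downarrow0).
\]
The Herglotz functions form a normal family, so the convergence is locally uniform and $m^*$ is Herglotz. By (H1) and (H2), $H_{q(t)}$ converges to the canonical system $H^*$ whose $m$ function is $m^*$.

(c) Write $s_t(x)$ for the function in (\ref{HV}) with $V=q(t)$. For fixed $x>0$, both $s_t(x)$ and $\int_0^{s_t(x)}H_{q(t)}$ are given by integrals over $(0,x)$ of products of zero energy solutions. They are therefore continuous at $t=0$. Since $\|H_{q(t)}\|\le1$, weak-$*$ convergence gives
\[
\int_0^{s_0(x)}H^*=\int_0^{s_0(x)}H_{q_0}\qquad\text{for all }x>0. \qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{Unique} and \ref{Initial}}\label{secpf}

It remains to recover $q$ from $q_0$ and $m^*$. The point is that, for large $z$, an admissible wave function grows in time as it would for $q=0$, up to a bounded factor.

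\begin{Lemma}\label{growth}
Let $q$ be a solution on $[0,T]$ and fix $x_0\in\R$. There is $C$ with the following property. If $z=k^2$, $\arg k\in\{\pi/8,3\pi/8\}$, $|k|\ge C$, and the wave function $\psi$ is right (upper sign) or left (lower sign) admissible at all times, then
\[
|\psi(x_0,t)|\le C\,\big|e^{\pm4ik^3t}\big|\,|\psi(x_0,0)|,\qquad0\le t\le T .
\]
\end{Lemma}

\begin{proof}
Since $\psi$ has no zeros, it has a continuous logarithm on the strip. Locally in $x$ we have $\psi\in L^\infty_tH^2_x$ and, by (\ref{time}), $\psi_t\in L^\infty_tH^{-1}_x$. Mollification in $x$ therefore justifies the rule $(\log\psi)_t=\psi_t/\psi$.

Put $m=\psi_x/\psi$. Then $q=m_x+m^2+z$ and $\psi_{xxx}/\psi=m_{xx}+3mm_x+m^3$, so (\ref{time}) becomes
\[
(\log\psi)_t=2m^3+6k^2m-m_{xx}.
\]
With $\mu=m\mp ik$ and $\lambda=\log\psi\mp(ikx+4ik^3t)$, this says
\[
\lambda_x=\mu,\qquad\lambda_t=\pm6ik\mu^2+2\mu^3-\mu_{xx}.
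\]
By Lemma \ref{asym}, $|\mu|\le C|k|^{-1/2}$ on $[x_0,x_0+1]\times[0,T]$. Take $\chi\in C_c^\infty(x_0,x_0+1)$ with integral one. After two integrations by parts, the equation for $\lambda_t$ shows that $\int\chi\lambda\,dx$ has a bounded time derivative. The equation for $\lambda_x$ shows that this integral differs from $\lambda(x_0,t)$ by a bounded amount. Hence $|\lambda(x_0,t)-\lambda(x_0,0)|\le C$, uniformly in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Initial}]
In view of Proposition \ref{Hstar}, we must only show that two solutions $q_1,q_2$ with the same $q_0$ and the same $H^*$ are equal. Let $u_j,v_j$ be the wave functions of Proposition \ref{Lax} for $q_j$. Fix $(x,t)$ and consider the entire function
\[
\Delta(z)=u_1(x,t,z)v_2(x,t,z)-v_1(x,t,z)u_2(x,t,z).
\]

For $z\in\C^+$, let $m^-(z)$ be the logarithmic derivative at $0$ of a left admissible solution for $q_0$, and put
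\[
\psi_j^+=u_j+m^*v_j,\qquad\psi_j^-=u_j+m^-v_j .
\]
At all times, $\psi_j^+$ is right admissible by Proposition \ref{Hstar}(b), and $\psi_j^-$ is left admissible by Proposition \ref{Mono}. Their initial values $\psi_0^\pm$ do not depend on $j$. At the point $(x,t)$ we have
\begin{equation}\label{Delta}
(m^--m^*)\,\Delta=\psi_1^+\psi_2^--\psi_1^-\psi_2^+ .
\end{equation}

Let $z=k^2\to\infty$ with $\arg k\in\{\pi/8,3\pi/8\}$. The exponentials of Lemma \ref{growth} cancel in each product, so the right side of (\ref{Delta}) is at most $C|\psi_0^+(x)\psi_0^-(x)|$ in modulus. The number $m^--m^*$ is the Wronskian of $\psi_0^+$ and $\psi_0^-$. Computing it at $x$ by Lemma \ref{asym} gives
\[
m^--m^*=\psi_0^+(x)\psi_0^-(x)\big(-2ik+o(1)\big).
\]
Hence $\Delta(z)=O(|z|^{-1/2})$ on the rays $\arg z=\pi/4,\,3\pi/4$. The same holds on the conjugate rays, because $\Delta$ is real on $\R$. These four rays divide the plane into sectors of opening $\pi/2$, and $\Delta$ has order at most $3/2<2$. The Phragm\'en--Lindel\"of principle and Liouville's theorem give $\Delta\equiv0$.

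Now fix $t$ and take $z=0$. Away from the isolated zeros of $u_1u_2$ we have $v_1/u_1=v_2/u_2$. Both Wronskians equal one, so differentiation in $x$ gives $u_1^2=u_2^2$. Thus $u_1=\pm u_2$ on each interval free of zeros, and
\[
q_1(t)=\frac{\partial_x^2u_1}{u_1}=\frac{\partial_x^2u_2}{u_2}=q_2(t)
\]
almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Unique}]
By (H1), $s_{q_0}=\infty$. Every solution with initial value $q_0$ therefore has $H^*=H_{q_0}$, and Theorem \ref{Initial} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
(a) At an interior time a solution is limit point at both ends, by Theorem \ref{Initial}. Apply Theorem \ref{Unique} forward in time and, through (\ref{reflect}), backward in time.

(b) Self-adjointness is the limit point property at both ends. The rest is a known argument; compare \cite{Rem}. Let $\psi^\pm$ be wave functions which are right and left admissible at all times, with Wronskian $W$, and let $\Psi_\pm(t)$ be the columns of their Cauchy data at $x=0$. The Weyl matrix of $q(t)$ is
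\[
\mathbf M_t=\frac{\Psi_+\Psi_-^\top+\Psi_-\Psi_+^\top}{2W}.
\]
The operator is unitarily equivalent to multiplication by the variable in $L^2(d\rho_t)$, where $\rho_t$ is the matrix measure of $\mathbf M_t$ \cite{Weid}. By Proposition \ref{Lax}, $\Psi_\pm(t)=U(z)\Psi_\pm(t')$, where $U$ is entire, real on $\R$ and of determinant one. So $\mathbf M_t=U\mathbf M_{t'}U^\top$, and Stieltjes inversion gives $d\rho_t=U\,d\rho_{t'}\,U^\top$. The map $f\mapsto U^\top f$ is the required unitary equivalence.

(c) The Miura transforms $p^2\pm p_x$ solve KdV. They are limit point at $+\infty$, since $\exp(\pm\int_0^xp)$ are positive zero energy solutions. By Theorem \ref{Unique}, two solutions $p$ with the same initial value have the same $p^2$ and the same $p_x$. The equation then shows that they have the same $p_t$.
\end{proof}

\section{Proof of Theorem \ref{Example}}\label{secex}

As in the approach of Cohen and Kappeler \cite{CK}, we insert into the Marchenko equation a solution of the linear equation that vanishes at $t=0$. By Theorem \ref{Unique}, this alone cannot give a nonzero solution on a strip. We therefore add a positive superposition of soliton terms which dominates it and keeps the Marchenko equation solvable everywhere.

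The first lemma is the classical dressing method \cite{AS,ZS}. We include the short proof, because our kernels grow at $+\infty$.

\begin{Lemma}\label{dress}
Let $F\in C^\infty(\R\times[0,\infty))$ be real and satisfy $F_t+8F_{sss}=0$. Assume that $F$ and all its derivatives decrease rapidly as $s\to-\infty$, locally uniformly in $t$. Assume also that $I+\Gamma$ is invertible for all $(x,t)$, where $\Gamma$ is the operator on $L^2(-\infty,x)$ with kernel $F(s+y,t)$. Let $K$ solve
\begin{equation}\label{Mar}
K(x,y,t)+F(x+y,t)+\int_{-\infty}^xK(x,s,t)F(s+y,t)\,ds=0,\quad y\le x .
\end{equation}
Then $q=2\frac{d}{dx}K(x,x,t)$ is a smooth real solution of KdV on $\R\times[0,\infty)$, rapidly decreasing at $-\infty$. For each $t$, $q(t)$ determines $F(\cdot,t)$.
\end{Lemma}

\begin{proof}
In the variables $x-y$ and $x-s$, (\ref{Mar}) is an equation in $L^2(0,\infty)$ which depends smoothly on $(x,t)$. It follows from this and from the equation itself that $K$ is smooth, and that all its derivatives decrease rapidly as $x+y\to-\infty$ with $x$ bounded above.

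Apply $\partial_x^2-\partial_y^2$ to (\ref{Mar}) and integrate by parts. This gives $(I+\Gamma)(K_{xx}-K_{yy})=-qF(x+y)$, whence
\begin{equation}\label{wave}
K_{xx}-K_{yy}=qK .
\end{equation}
Next let $D=\partial_x+\partial_y$, and write $[A,G]=\int_{-\infty}^xA(x,s)G(s+y)\,ds$. Then $D[A,G]=[DA,G]+[A,2G']$. Applying $D-2\partial_y$ to (\ref{Mar}) gives
\[
(I+\Gamma)DK=2K_y,\qquad\text{that is,}\qquad[DK,F]=K_y-K_x .
\]
Applying $\partial_t+D^3$ to (\ref{Mar}), and using these identities and (\ref{wave}), we find
\[
(I+\Gamma)(K_t+D^3K)=-3D[DK,2F_s]=6\partial_y(K_{xx}-K_{yy})=6qK_y .
\]
Hence $K_t+D^3K=3qDK$. On the diagonal this reads $w_t+w_{xxx}=6w_x^2$ for $w=K(x,x,t)$, and so $q=2w_x$ solves KdV.

By (\ref{wave}), for real $k\neq0$ the function $e^{-ikx}+\int_{-\infty}^xK(x,y,t)e^{-iky}dy$ solves (\ref{Se}) with $V=q(t)$ and $z=k^2$. It is the unique solution asymptotic to $e^{-ikx}$ at $-\infty$. So $q(t)$ determines $K$ at time $t$. If two kernels $F$ have the same $K$, their difference $\delta$ satisfies
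\[
\delta(\xi)+\int_0^\infty K(x,x-r,t)\,\delta(\xi-r)\,dr=0,\qquad\xi\le2x .
\]
For $x$ near $-\infty$ the kernel has $L^1$ norm less than one, so $\delta$ vanishes near $-\infty$. For any $x$ the equation is then a homogeneous Volterra equation on a finite interval, and $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Example}]
Put $a=1+2/(2+\eps)\in(1,2)$ and $b=\cos(a\pi/4)>0$. For $\zeta\neq0$ with $0\le\arg\zeta\le\pi/2$, and for $r>0$, define
\[
g(\zeta)=\exp\Big(-(e^{-i\pi/4}\zeta)^a-(e^{-i\pi/4}\zeta)^{-1}\Big),\qquad
\sigma(r)=e^{-b(r^a+1/r)} .
\]
Then $|g(\zeta)|\le\sigma(|\zeta|)\le1$. Let
\begin{align*}
N(s,t)&=\re\Big[\int_0^\infty e^{rs-8r^3t}g(r)\,dr-i\int_0^\infty e^{irs+8ir^3t}g(ir)\,dr\Big],\\
F^\vartheta(s,t)&=\int_0^\infty e^{rs-8r^3t}\sigma(r)\,dr+\vartheta N(s,t),\qquad|\vartheta|\le\tfrac14 .
\end{align*}
Since $a>1$, these functions are smooth on $\R\times[0,\infty)$, and they solve $F_t+8F_{sss}=0$. They have the decay required in Lemma \ref{dress}, because $\sigma(r)$, $g(r)$ and $g(ir)$, extended by zero, are Schwartz functions.

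Let us check invertibility. The real exponentials enter $F^\vartheta$ with the density $\sigma+\vartheta\re g\ge0$, so they contribute a nonnegative operator to $\Gamma$. The rest of $F^\vartheta$ has the form $\int_\R e^{irs}p(r)\,dr$ with $|p|\le|\vartheta|/2$. By Plancherel's theorem it contributes an operator of norm at most $\pi|\vartheta|$. Thus $I+\Gamma\ge1-\pi/4$ for all $(x,t)$, and Lemma \ref{dress} yields smooth solutions $q^\vartheta$.

Cauchy's theorem in the quadrant gives $N(s,0)=0$. So all $q^\vartheta$ have the same initial value $q_0$.

Suppose that $N(\cdot,t)\equiv0$ for some $t>0$. The entire function
\[
f(s)=\int_0^\infty e^{rs-8r^3t}\re g(r)\,dr
\]
has order at most $3/2$ and is bounded for $\re s\le0$. By assumption it is also bounded on $\R$. The Phragm\'en--Lindel\"of principle makes it constant, and $f(-\infty)=0$. Hence $\re g=0$ on $(0,\infty)$. This is false, since the phase $r^a\sin(a\pi/4)-(\sqrt2\,r)^{-1}$ of $g(r)$ takes every real value. By the last assertion of Lemma \ref{dress}, the functions $q^\vartheta(t)$ are distinct for each $t>0$.

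It remains to estimate $q_0$. Fix $x$, take $t=0$, and work in the real space $L^2(\sigma\,dr)$ with
\[
e(r)=e^{rx},\qquad\varphi(r)=e^{rx}+\int_{-\infty}^xK(x,s,0)e^{rs}ds .
\]
Equation (\ref{Mar}) says that $K(x,y,0)=-\int\varphi(r)e^{ry}\sigma(r)\,dr$. Consequently $(I+A)\varphi=e$, where $A\ge0$ has the kernel $e^{(r+r')x}/(r+r')$. In particular $\|\varphi\|\le\|e\|$.

Put $S=\langle e,\varphi\rangle=-K(x,x,0)$ and $P=\langle e/r,\varphi\rangle$. Pair the equation $(I+A)\varphi=e$ with $r\varphi$ and with $\varphi/r$, and symmetrize the double integrals. They converge absolutely because $\varphi/e$ is bounded. We obtain
\[
\langle re,\varphi\rangle=\langle r\varphi,\varphi\rangle+\tfrac12S^2,\qquad
\langle\varphi/r,\varphi\rangle=P-\tfrac12P^2\le\tfrac12 .
\]
Differentiating $S=\langle e,(I+A)^{-1}e\rangle$ in $x$ gives $S'=2\langle re,\varphi\rangle-S^2$. We arrive at the trace formula familiar from multisolitons,
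\[
q_0(x)=-4\langle r\varphi,\varphi\rangle\le0 .
\]
For $r\ge1$, the equation for $\varphi$ gives $|\varphi(r)|\le e^{rx}(1+\|e\|^2)$. Splitting the integral at any $\Lambda\ge1$, we find
\begin{equation}\label{split}
-q_0(x)\le2\Lambda^2+4(1+\|e\|^2)^2\int_\Lambda^\infty re^{2rx-br^a}dr .
\end{equation}
Let $X=1+\max(x,0)$. Young's inequality gives $\|e\|^2\le\exp(CX^{a/(a-1)})$. Take $\Lambda=\kappa X^{1/(a-1)}$ with $b\kappa^{a-1}\ge4$. Then $2rx\le br^a/2$ for $r\ge\Lambda$, and the integral in (\ref{split}) is at most $C\exp(-b\kappa^aX^{a/(a-1)}/4)$. For a large fixed $\kappa$, the last term of (\ref{split}) is therefore bounded. Since $2/(a-1)=2+\eps$, we conclude that $-q_0(x)\le CX^{2+\eps}$.
\end{proof}

Remark. By Theorem \ref{Initial}, this $q_0$ has $s_{q_0}<\infty$, and the solutions $q^\vartheta$ attach pairwise different canonical systems to the end of $H_{q_0}$.

\appendix
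\section{Proof of Proposition \ref{Lax}}

For rough $q$ the time equation cannot be imposed at a single point $x$. We impose it on two averages, and then show by mollification that it holds everywhere.

\begin{proof}[Proof of Proposition \ref{Lax}]
Let $B=\sup_t\|q(t)\|_{L^2(-1,2)}$ and choose $\delta\in(0,1)$ with $B\delta^{3/2}+\delta^2\le1/2$. Given $Z\ge1$, put $\ell=\delta Z^{-1/2}$. If $|z|\le Z$ and $\|V\|_{L^2(0,1)}\le B$, then
\begin{equation}\label{small}
\ell\int_0^\ell(|V|+|z|)\,dx\le\frac12 .
\end{equation}
Fix $0\le\chi\in C_c^\infty(0,1)$ with integral one. Let $\omega_0(x)=\ell^{-1}\chi(x/\ell)$ and $\omega_1=-\ell\omega_0'$, and define the moments $a_j(f)=\int\omega_jf$ for $j=0,1$. For a solution $f$ of (\ref{Se}), with suprema taken over $[0,\ell]$,
\[
\sup|f|\le|a_0(f)|+\ell\sup|f'|,\qquad
\ell\sup|f'|\le|a_1(f)|+\tfrac12\sup|f| .
\]
Hence
\begin{equation}\label{moments}
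\sup|f|+\ell\sup|f'|\le4\big(|a_0(f)|+|a_1(f)|\big).
\end{equation}
So $a=(a_0,a_1)$ is an isomorphism from the solution space onto $\C^2$, and its inverse is holomorphic in $z$.

If $\psi$ is a wave function, (\ref{time}) shows that its moments satisfy
\begin{equation}\label{ode}
\frac{d}{dt}a_j=\int\big(\omega_j'''\psi+3(q+z)\omega_j\psi_x\big)\,dx,\qquad j=0,1 .
\end{equation}
Expressing $\psi(\cdot,t)$ through its moments turns this into a linear system $a'=\mathcal A(t,z)a$. Here $\mathcal A$ is continuous in $t$ and holomorphic in $z$, and $\|\mathcal A\|\le C\ell^{-3}$ by (\ref{small}) and (\ref{moments}). This proves uniqueness.

Conversely, solve (\ref{ode}) with the given initial moments, and let $\psi(\cdot,t)$ be the solution of (\ref{Se}) for $q(t)$ with moments $a(t)$. Then $\psi$ and $\psi_x$ are continuous. For fixed initial Cauchy data they are holomorphic in $|z|<Z$, and Gronwall's inequality, first in $t$ and then in $x$, bounds them by $C\exp(CZ^{3/2})$ on compact sets. Once (\ref{time}) is verified, uniqueness shows that $\psi$ does not depend on $Z$, and that $u,v$ are real for real $z$.

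To verify (\ref{time}), let $q^\eps=\eta_\eps*q$ be a standard mollification in $x$, with $0<\eps<1$. This function and its $x$ derivatives are locally Lipschitz in $t$, and
\[
q^\eps_t+q^\eps_{xxx}-6q^\eps q^\eps_x=r^\eps_x,\qquad
r^\eps=3\big(\eta_\eps*q^2-(q^\eps)^2\big).
\]
For each $t$, $q^\eps(t)\to q(t)$ in $L^2_{loc}$, with bounds uniform in $t$. Thus $r^\eps\to0$ in $L^1([-R,R]\times[0,T])$ for every $R\ge1$.

Define $\psi^\eps$ by (\ref{Se}) and (\ref{ode}) with $q^\eps$ in place of $q$, keeping the initial moments. The coefficients of (\ref{ode}) converge boundedly at each $t$. Hence $\psi^\eps(t)\to\psi(t)$ in $C^1[-R,R]$ for each $t$, with bounds uniform in $\eps$ and $t$. For almost every $t$ put
\begin{align*}
E&=\psi^\eps_t+\psi^\eps_{xxx}-3(q^\eps+z)\psi^\eps_x\\
&=\psi^\eps_t-(2q^\eps+4z)\psi^\eps_x+q^\eps_x\psi^\eps .
\end{align*}
By (\ref{ode}), both moments of $E$ vanish. Differentiating the second expression twice in $x$, and using $\psi^\eps_{xx}=(q^\eps-z)\psi^\eps$, gives Lax's identity
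\[
E_{xx}-(q^\eps-z)E=\big(q^\eps_t+q^\eps_{xxx}-6q^\eps q^\eps_x\big)\psi^\eps=r^\eps_x\psi^\eps .
\]
Let $G(\cdot,y)$ solve (\ref{Se}) for $q^\eps(t)$ with Cauchy data $(0,1)$ at $y$. Variation of constants and an integration by parts give
\[
E(x)=f(x)-\int_0^x\partial_y\big[G(x,y)\psi^\eps(y)\big]r^\eps(y)\,dy ,
\]
where $f$ solves the homogeneous equation; the boundary term at $y=0$ has been included in $f$. On $[-R,R]$ the functions $G$, $G_y$, $\psi^\eps$ and $\psi^\eps_y$ are bounded uniformly in $\eps$ and $t$. So the integral is $O(\|r^\eps(t)\|_{L^1(-R,R)})$. Since $a(E)=0$, the same bound holds for $a(f)$, and then for $f$ on $[-R,R]$ by (\ref{moments}) and Gronwall's inequality. Therefore $E\to0$ in $L^1([-R,R]\times[0,T])$, and (\ref{time}) follows in the limit.

Finally, let $\phi,\psi$ have parameters $\zeta,z$ with $|\zeta|,|z|\le Z$, and let $E_\phi,E_\psi$ be the errors of their approximations. We omit the superscript $\eps$. The second expression for $E$, together with (\ref{Se}), gives
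\begin{align*}
W_t={}&(\zeta-z)\big[4\phi_x\psi_x+(4\zeta+4z-2q)\phi\psi\big]\\
&+(\phi E_\psi-\psi E_\phi)_x+2(\psi_xE_\phi-\phi_xE_\psi).
\end{align*}
Because $(\phi\psi)_{xx}=2\phi_x\psi_x+(2q-\zeta-z)\phi\psi$, the square bracket equals the one in (\ref{Wt}). The second line tends to zero in the sense of distributions as $\eps\to0$, which proves (\ref{Wt}).
\end{proof}

\end{document}
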